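# The 1-bounded entropy of $L^\infty(O_N^+)$ has order $N^2$

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathcal A=\mathcal A_o(I_N)$ be the universal $*$-algebra generated by the self-adjoint entries of an $N\times N$ unitary $u$. Let $\varphi$ be its Haar trace and $\mathcal M_N=L^\infty(O_N^+)$ its von Neumann algebra. For $N\ge3$ this is a II$_1$ factor [VV].

**Previous results.** Vergnioux [V2] proved that $\beta_1^{(2)}(\mathcal A)=0$. Collins, Härtel and Thom [CHT] deduced that all $L^2$-Betti numbers vanish. Brannan, Collins and Vergnioux [BCV] showed that $u$ has free entropy dimension $1$ for $N\geq4$. The strongest form of the vanishing theorem is due to Brannan and Vergnioux [BV]: $\mathcal M_N$ is strongly 1-bounded. By [H], this means $h(\mathcal M_N)<\infty$, where
$$h(\mathcal M_N)=\sup_{\epsilon>0}\ \inf_{\mathcal O}\ \limsup_{n\to\infty}\ n^{-2}\log K_\epsilon^{\rm orb}\big(\Gamma^{(n)}(\mathcal O)\big).$$
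Here $\Gamma^{(n)}(\mathcal O)$ consists of the tuples of Hermitian $n\times n$ matrices of norm at most $2$ whose law lies in the neighbourhood $\mathcal O$ of the law of $u$. The number $K^{\rm orb}_\epsilon$ is the $L^2$ covering number modulo unitary conjugation.

The 1-bounded entropy $h$ is an isomorphism invariant, and it is infinite for interpolated free group factors [H]. Hayes, Jekel and Kunnawalkam Elayavalli proved $h(M^t)=t^{-2}h(M)$ for II$_1$ factors, and noted that no algebra with $0<h<\infty$ was known [HJK1]. I know of no later example.

We make the vanishing theorem quantitative and show that the resulting bound has the right order.

**Theorem.** There are absolute constants $c,C,N_0>0$ such that:

1. $h(\mathcal M_N)\le CN^2$ for all $N\ge3$.
2. $h(\mathcal M_N)\ge cN^2$ for all $N\ge N_0$.
3. $\mathcal M_N$ embeds in $L(\mathbb F_2)$ for all $N\ge N_0$.

The properties of $h$ just quoted give the following consequences.

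**Corollary.**

- There is an absolute $C'$ such that $\mathcal M_N\not\cong\mathcal M_{N'}$ whenever $N\geq 3$ and $N'\ge C'N$.
- For $N\ge N_0$ we have $0<h(\mathcal M_N)<\infty$, and $\mathcal M_N$ has trivial fundamental group.
- $L(\mathbb F_2)$ has non-amenable subfactors that are not interpolated free group factors.

For contrast, the free group factors have been announced to be all isomorphic [O]. That result is not used here. I do not compute $N_0$, and I do not prove that all the $\mathcal M_N$ are pairwise non-isomorphic.

**Method.** Vergnioux's theorem says that the relations of $\mathcal A$ have no non-inner infinitesimal $L^2$-deformations. The shift structure of his edge-reversing operator [V1] provides many approximate ones. We drive a free stochastic differential equation along them, choosing the covariance so that the Itô correction cancels the error in the relations. Quantum symmetry forces the limit to have the Haar law. The limit remains correlated with a semicircular matrix, which gives the entropy bound. The idea of advancing along almost flat directions is borrowed from Subag's algorithm for spin glasses [S].

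Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line. In particular, they do not depend on $N$.

## 2. Kernels and the upper bound

Let $(\mathcal P,\tau)$ be a tracial von Neumann algebra. We also write $\tau$ for the normalized traces on matrices and tensor products. For $x\in M_N(\mathcal P)$ put
$$x^t=(x_{ji}),\qquad \bar x=(x_{ij}^*),\qquad \operatorname{tr}x=N^{-1}\textstyle\sum_i x_{ii}\in\mathcal P\subset M_N(\mathcal P).$$
Call $x$ *real* if $x=\bar x$. Recall that $\|x^t\|\le N\|x\|$.

A *kernel* is an element of $\mathcal N=M_N\otimes M_N\otimes(\mathcal P\bar\otimes\mathcal P^{op})$. Subscripts $1,2$ refer to the two $\mathbb C^N$ legs. With basis $f_i$ and matrix units $f_{ij}$, put
$$L_x=\sum f_{ij}\otimes1\otimes x_{ij}\otimes1,\qquad R_x=\sum1\otimes f_{ji}\otimes1\otimes x_{ij}^{op}.$$
Let $\Sigma$ be the flip and $e$ the projection onto $\omega=N^{-1/2}\sum f_i\otimes f_i$. Algebraic kernels act on matrices by $L_xR_y\#z=xzy$. Thus $\Sigma\#z=z^t$ and $e\#z=\operatorname{tr}z$.

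Define the conditional expectations $\beta_L(L_xR_y)=x\tau(y)$ and $\beta_R(L_xR_y)=\tau(x)y$, and put $\beta=\beta_L+\beta_R$. Note that $\beta_L(e)=\beta_R(e)=N^{-2}$. Finally set
$$\Theta_v=-L_{v^*}\Sigma R_{v^*},\qquad\text{so that}\qquad \Theta_v\#z=-v^*(zv^*)^t,\quad \Theta_v^*\#z=-(vz)^tv .$$

The map $\iota(u_{ij})=\sum_ku_{ki}\otimes u_{kj}^{op}$ is the coproduct followed by the isomorphisms $u_{ij}\mapsto u_{ji}$ and $u_{ij}\mapsto u_{ij}^{op}$. It is therefore a trace-preserving embedding of $\mathcal A$. We have $\Theta_u=-\iota(u)_1\Sigma$, which up to sign is a version of the edge-reversing operator.

**Proposition 2.1.** The spectral measure of $\Theta_u$ with respect to $N^2\tau$ is
$$\delta_1+\delta_{-1}+(N^2-4\cos^2\theta)\,\frac{d\theta}{2\pi}.$$

*Proof.* For $k\geq1$, expanding indices shows that $(-1)^kN^2\tau(\Theta_u^k)$ is the trace of rotation by two steps on the fixed vectors of $u^{\otimes k}$. (Rotation traces are used similarly in [KRVV].) The noncrossing pairings form a basis of this space [B], and rotation permutes them.

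An invariant pairing contains a pair of neighbours and all its translates by two. So the trace is $0$ for odd $k$, $1$ for $k=2$, and $2$ for even $k\geq4$. These are the moments of the stated measure. ∎

For a unitary $v$ put $\partial_v=(1-L_{v^*}R_v)e$ and $D_v=|1-\Theta_v|^2+\partial_v\partial_v^*$. We have $\partial_u=(1+\Theta_u^*)e$ and $\Theta_u^2e=e$. Since $\|\sum u_{ii}\|=2$, we also have $\partial_u^*\partial_u\ge(2-4/N)e$.

By Proposition 2.1, the range of $\partial_u$ is therefore all of $\ker(1-\Theta_u)$. These two spaces parametrize the inner derivations and all derivations into the coarse bimodule, so this recovers $\beta_1^{(2)}=0$. Moreover, for $N\ge3$,
$$\tau\big(1_{[0,s^2]}(D_u)\big)\le2s\qquad(s>0).\tag{2.1}$$

**Proof of Theorem (1).** We use Jung's iteration [J], in the form of [HJK2], keeping the constants independent of $N$.

Replace each microstate $X\in M_N(M_n)$ by a unitary $V$ with $X=V|X|$. As $\mathcal O$ shrinks, $\|X-V\|_2$ and $\|V-\bar V\|_2$ tend to $0$ and the law of $D_V$ tends to that of $D_u$, uniformly in $n$.

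Fix $\epsilon\le10^{-3}$. We claim that, for small $\mathcal O$, a set of such unitaries with orbital diameter at most $\epsilon$ splits into at most $\exp(C\sqrt\epsilon N^2n^2)$ sets of orbital diameter at most $\epsilon/2$.

Fix $V$ in the set, and conjugate each other member $V'$ so that it is as close as possible to $V$. Write $Z=V^*V'-1=Z_0+Z_1$, with $Z_0$ Hermitian and $Z_1$ skew-Hermitian. Unitarity, minimality and approximate reality give, respectively,
$$Z_0=-\tfrac12Z^*Z,\qquad \partial_V^*\#Z_1=0,\qquad \|(1-\Theta_V)\#Z_1+(1+\Theta_V)\#Z_0\|_2\le\tfrac12\epsilon^{3/2}.$$

Cutting the spectrum of $Z^*Z$ at $\epsilon$ shows that $Z_0$ is within $\epsilon^{3/2}$ of a matrix of rank at most $\epsilon Nn$ and norm at most $2$. Such matrices have an $\epsilon^{3/2}$-net of size $(C/\epsilon)^{C\epsilon N^2n^2}$. If $Z$ and $Z'$ share a net point, then
$$\|Z_0-Z_0'\|_2\le4\epsilon^{3/2},\qquad \|D_V^{1/2}\#(Z_1-Z_1')\|_2\le9\epsilon^{3/2}.$$
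Take $s=100\sqrt\epsilon$. On the spectral subspace $D_V>s^2$, the component of $Z_1-Z'_1$ has norm at most $0.09\epsilon$. By (2.1), the complementary subspace has complex dimension at most $3sN^2n^2$. Its $\epsilon$-ball splits into $C^{sN^2n^2}$ sets of diameter $\epsilon/5$. This proves the claim.

The group $U(Nn)$ splits into $C^{N^2n^2}$ sets of diameter $10^{-3}$. Iterating the claim and summing the geometric series proves (1). ∎

## 3. An equivariant model

From now on $N$ is large. Let $\mathcal P$ be generated by the following freely independent variables:

- the entries of three real $N\times N$ matrices $G,G',G''$, each entry semicircular of variance $1/N$;
- the entries of a matrix $W_t$, each a circular Brownian motion of variance $t/N$.

Then $\mathcal P\cong L(\mathbb F_\infty)\subset L(\mathbb F_2)$ [VDN]. Let $\mathcal P_t$ be generated by the entries of $G,G',G''$ and of $W_s$ for $s\le t$.

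Noncrossing pairings are invariant vectors of $O_N^+$. Hence, by the free Wick formula, there is a trace-preserving action $\alpha:\mathcal P\to\mathcal M_N\bar\otimes\mathcal P$ that multiplies $G,G',G''$ on the left by $u$ and fixes $W$ (compare [Cu]). Call a matrix $x$ *equivariant* if $\alpha(x)=ux$, and *invariant* if $\alpha(x)=x$.

The algebra $\mathcal A$ is the direct sum of the coefficient spaces of its irreducible representations, indexed by a *degree* $n\ge0$ [B]. Call a kernel $K$ *admissible* if it is a finite sum of tensors of elements of spectral subspaces of $\alpha$, and
$$(\alpha\otimes\alpha)K=(\iota\otimes{\rm id})\tilde K\quad\text{for some }\tilde K\in\mathcal A\odot\mathcal N.$$
Put $\mathbb EK=(\varphi\otimes{\rm id})\tilde K$.

Admissible kernels form a $*$-algebra. It contains $e$, and $L_z,R_z$ for invariant $z$; for these, $\tilde K=K$. It also contains $\Theta_v$ for equivariant $v$, with
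$$\tilde\Theta_v=-A_1u_1B_1\Sigma,\qquad A_1=L_{v^*},\quad B_2=R_{v^*}.$$
The entries of the $N\times N$ matrix $A$ commute with those of $B$. Admissible kernels have three properties.

- **(A1)** If $z$ is invariant, so is $K\#z$. Indeed, $a\mapsto\iota(a)\#1$ is the counit.
- **(A2)** $\beta_L(K)=\beta_L(\mathbb EK)$, and likewise for $\beta_R$ and $\tau$. Indeed, applying $\varphi$ to either leg of $\iota(a)$ gives $\varphi(a)1$.
- **(A3)** The degree $n$ part of $\tilde K$ comes from an admissible kernel. That kernel is obtained by applying the $n$th spectral projection of $\alpha$ to the factor $\mathcal P$ of $K$.

Put $\mathcal H_0=\mathbb C^N\otimes\mathbb C^N\otimes L^2(\mathcal P\bar\otimes\mathcal P^{op})$ and $\mathcal H=\mathcal H_0\otimes L^2(\mathcal M_N)$. Let $\Omega\xi=\xi\otimes1$, and let $E_n$ be the projection of $\mathcal H$ onto degree $n$. We let $K$ act on $\mathcal H$ through $\tilde K$ and drop the tilde. Then $\mathbb EK=\Omega^*K\Omega$.

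### Jones–Wenzl projections

Let $p_n$ be the Jones–Wenzl projection on $(\mathbb C^N)^{\otimes n}$, with range $H_n$ of dimension $d_n$. Let $q<1$ solve $q+q^{-1}=N$, and put $q_n=d_n/d_{n+1}$. Then $Nq=1+q^2\le2$ and $0\le q-q_n\le q^{2n+3}$.

Let $e_n$ be $e$ acting on letters $n,n+1$. Wenzl's recursion reads
$$r_n:=p_n-p_{n+1}=Nq_{n-1}\,p_ne_np_n.$$
It gives $\|r_n\xi\|\le\sqrt2\|e_np_n\xi\|$. Together with $e_ne_{n-1}e_n=N^{-2}e_n$, it also gives $\|e_nr_{n-1}\|\le\sqrt2/N$. Since $e_np_n=p_{n-1}e_n-e_nr_{n-1}$, we obtain
$$\|r_n\xi\|\le\sqrt2\|e_n\xi\|+\tfrac2N\|r_{n-1}\xi\|.\tag{3.1}$$
Summing gives
$$\|(1-p_n)\xi\|\le C\textstyle\sum_{j<n}\|e_j\xi\|.\tag{3.2}$$

By Peter–Weyl, $L^2(\mathcal M_N)=\bigoplus H_n\otimes H_n$. Call the two factors the *row word* and the *column word*. Left multiplication by $u_{ij}$ is $u^+_{ij}+u_{ij}^-$, where
$$u_{ij}^+=\sqrt{q_n}\,s_i\otimes s_j\ \text{ in degree }n,\qquad s_i\xi=p_{n+1}(\xi\otimes f_i),\qquad u^-_{ij}=(u^+_{ij})^*.$$
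Right multiplication has the same form, with $t_i\xi=p_{n+1}(f_i\otimes\xi)$ in place of $s_i$.

Accordingly $\Theta=\Theta_v$ splits as $\Theta_++\Theta_-$, raising and lowering degree. The operator $\Theta_+$ applies $B$ to leg 2 and appends that leg to the column word. It moves leg 1 to position 2. It then creates a new leg 1, paired with a new row letter, and applies $A$ to it.

To iterate, label the original legs $2,1$ by $[-1],[0]$ and the created legs by $[1],\dots,[m]$. Let $\varpi_m=\sum_If_I\otimes f_I$ pair the created legs with $m$ new row letters. In degree $n$,
$$\Theta_+^m=(-1)^m\,p^{\rm col}_{n+m}\,B_{[m-2]}\cdots B_{[-1]}\,A_{[m]}\cdots A_{[1]}\,V_m,\qquad V_m=\sqrt{d_n/d_{n+m}}\;p^{\rm row}_{n+m}\varpi_m .\tag{3.3}$$
The map $V_m$ is an isometry.

Suppose $v$ is unitary. Comparing degrees in $\Theta^*\Theta=\Theta\Theta^*=1$ shows that $\Theta_+=\Theta\mathsf P=\mathsf Q\Theta$ for projections $\mathsf P,\mathsf Q$. Explicitly,
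$$\mathsf P=B_2^*\,p^{\rm col}_{n+1}B_2,\qquad 1-\mathsf Q=A_1\,p^{\rm row}_{n+1}A_1^*,$$
where the extra letter is leg 2 and leg 1 respectively. Hence **$\mathsf P$ commutes with $\mathsf Q$ and with $L_z$ for invariant $z$.**

The operator $\Theta^*$ has the same form as $\Theta$, with the two legs exchanged, the two words exchanged, and $(A,B)$ replaced by $(B^*,A^*)$. We call this symmetry *time reversal*. It replaces $\Theta_\pm$ by $\Theta_\mp^*$.

## 4. Propagation estimates

In Sections 4 and 5, $x$ is real and equivariant, and $\Delta=x^*x-1$ satisfies $\|\Delta\|\le\rho$ with $\rho$ small. Put $v=x|x|^{-1}$ and $\Theta=\Theta_v$.

Since $\|v-x\|\le\rho$, we have $\|N^{-1}\sum|v_{ij}-v_{ij}^*|^2\|^{1/2}\le2\rho$. Using $A_2\omega=(A^t)_1\omega$, this gives
$$\|A_1A_2\omega-\omega\|\le2\rho,\qquad\|B_1B_2\omega-\omega\|\le2\rho.\tag{4.1}$$
Lemmas 4.1–4.3 use only (4.1), unitarity, and the commutation of the entries of $A$ with those of $B$. They therefore also hold after time reversal.

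Fix an integer $\ell$ with $\log^2(1/\rho)\le\ell\le\rho^{-1/2}$. Write $X\approx Y$ for $\|X-Y\|\le\ell^C\rho$.

Let $\Pi$ be the projection onto $\ker e\cap\ker e\Theta^*$. Put $\pi_j=((1-e)(1-\Theta e\Theta^*))^j$, an admissible kernel of degree at most $2j$.

**Lemma 4.1.**

(a) $\|\Theta_-\Theta_+\psi\|\le\sqrt2\|e\psi\|+\frac2N\|\Theta_-\psi\|+C\rho\|\psi\|$, and $\|e\Theta_+^2\|\le2\rho$.

(b) The operators $\Theta_-\Theta_+^j$, $\Theta_-^j\Theta_+$ and $\Theta_-^j(1-\Pi)$ have norm at most $C(4^{-j}+\rho)$.

(c) $\|e\Theta e\|\le3/N$, $\ \|\pi_j-\Pi\|\le2^{-j}$, and $\|[\Theta,\Pi]\|\le C\rho$.

*Proof.* (a) In degree $n$, regard legs $2,1$ as column letters $n+1,n+2$, and put $\xi=B_1B_2\psi$. Then $\|\Theta_-\psi\|=\|r_n\xi\|$ and $\|\Theta_-\Theta_+\psi\|=\|r_{n+1}\xi\|$. Apply (3.1) and (4.1). The second bound follows from (3.3), (4.1) and $eV_2=0$.

(c) We have $\omega^*\Theta\omega=-N^{-1}\sum u_{ij}(BA)_{ji}$. The row $(s_i\otimes s_j)_{ij}$ is a contraction and $BA$ is unitary. So $u^+$ and $u^-$ each contribute at most $\sqrt{qN}/N$. Thus the ranges of $e$ and $\Theta e$ are almost orthogonal, which gives the bound for $\pi_j$. Also $\Theta^2=A_1A_2u_1u_2B_1B_2$, so $\|\Theta^2e-e\|\le4\rho$. This gives the commutator bound.

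(b) The first bound follows from (a) by induction, and the second by time reversal. Time reversal also gives $\|\Theta_-^2e\|\le2\rho$. A unit vector in the range of $1-\Pi$ has the form $e\xi+\Theta e\xi'$ with $\|\xi\|,\|\xi'\|\le2$. The third bound follows. ∎

**Lemma 4.2 (escape).** Let $0<c\le\log2$ and $M\ge1$. Suppose $\|\eta\|\le C$ and $\|\Theta_-^j\eta\|\le Me^{-cj}+\ell^C\rho$ for all $j$. Then for $0\le i\le k\le100\ell$,
$$\|\Theta^k\Pi\eta-\Theta_+^{k-i}\Theta^i\Pi\eta\|\le C_cMe^{-ci}+\ell^C\rho .$$

*Proof.* Put $\psi_k=\Theta^k\Pi\eta$ and $a_k=\|\Theta_-\psi_k\|$. By Lemma 4.1(c), $e\psi_k\approx0$. We have
$$\Theta_-\psi_k=\Theta_-^{k+1}\Pi\eta+\sum_{i<k}\Theta_-^{k-i}\Theta_+\psi_i.$$
Since $\mathsf P$ and $\mathsf Q$ commute, $\Theta_-^j\Theta_+\psi=\Theta_-^j\mathsf Q(1-\mathsf P)\Theta_+\psi$ for $j\geq1$. Its norm is therefore at most $\|\Theta_-^j\Theta_+\|\,\|\Theta_-\Theta_+\psi\|$. Lemma 4.1 now gives
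$$a_k\le CMe^{-ck}+\frac CN\sum_{i<k}4^{i-k}a_i+\ell^C\rho .$$
For large $N$, induction yields $a_k\le CMe^{-ck}+\ell^C\rho$. The norm in the statement is at most $a_i+\dots+a_{k-1}$. ∎

The next lemma is an approximate form of Fell's absorption principle.

**Lemma 4.3.** There is a degree-preserving unitary $U$, acting only on the column word and on $\mathcal P^{op}$, such that $U\Omega=\Omega$ and $U^*\Theta U\approx-A_1u_1\Sigma$ in degrees at most $100\ell$.

*Proof.* By (3.2) and (4.1), the product $B_n\cdots B_1$, acting on $n$ letters, commutes with $p_n$ up to $Cn\rho$. Let $U$ be the polar part of $p_nB_n\cdots B_1p_n$ for $n\le200\ell$, and $1$ in higher degrees.

Then $u_1^+B_1U\approx Uu_1^+$. The operator $u^-_1$ contracts the leg with the last column letter by $\sqrt{Nq_{n-1}}\,\omega^*$. So (4.1) also gives $u_1^-B_1U\approx Uu^-_1$. ∎

Call $\eta:\mathcal H_0\to\mathcal H$ a *turn at $n$* if, for all $j\ge0$,
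$$\|\Theta_-^j\eta\|+\|\Theta_+^{*j}\eta\|+\Big\|\sum_{|m-n|\ge j}E_m\eta\Big\|\le Ce^{-cj}+\ell^C\rho .$$
Such an $\eta$ lies near degree $n$ and cannot descend far in either time direction. For example, $\Omega$ is a turn at $0$. By Lemma 4.1(c), so is $L_z\Pi\Omega$ for any invariant contraction $z$.

**Lemma 4.4.** If $\eta,\eta'$ are turns at $n,n'$ and $|k|\le100\ell$, then
$$\|\eta^*\Theta^k\Pi\eta'\|\le Ce^{-c(|k|+|n-n'|)}+\ell^C\rho.$$

*Proof.* By taking adjoints and reversing time, assume $n'\ge n$ and $k\ge0$. Put $d=k+n'-n$, which we may assume positive, and $i=\min(k,\lfloor d/10\rfloor)$.

Up to the allowed error, Lemma 4.2 lets us replace $\Theta^k\Pi\eta'$ by $\Theta_+^{k-i}\Theta^i\pi_{\lfloor d/10\rfloor}\eta'$. We may then truncate $\eta,\eta'$ to degrees within $d/10$ of $n,n'$. The right factor now has degrees at least $n+d/2$, and $\eta$ has degrees at most $n+d/10$. So the product vanishes. ∎

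For invariant $z$ define the invariant matrices
$$\Lambda_+z=Nq\operatorname{tr}(vzv^*)+q^2\,\Theta^*\#z,\qquad \Lambda_-z=Nq\,v^*\operatorname{tr}(z)v+q^2\,\Theta\#z,$$
and the kernels $Z_\pm(z)=\Theta^{\mp1}L_z\Theta^{\pm1}-L_{\Lambda_\pm z}$.

**Lemma 4.5.** If $\|z\|\le1$ and $0\le l\le\ell$, then $Z_\pm(z)\Theta^{\pm l}\Pi\Omega$ is a turn at $l$.

*Proof.* Write $Z_\pm=Z_\pm(z)$.

*Step 1: reduction.* Localization near degree $l$ follows from Lemmas 4.1(c) and 4.2. We show below that for $j\le\ell$, in degrees at most $4\ell$, the four operators
$$\Theta_-^jZ_+\Theta_+^j,\qquad \Theta_+^{*j}Z_-\Theta_-^{*j},\qquad \Theta_+^{*j}Z_+\Theta_+^j,\qquad \Theta_-^jZ_-\Theta_-^{*j}\tag{4.2}$$
have norm at most $Ce^{-cj}+\ell^C\rho$.

This suffices. For $j\le l/2$, use Lemma 4.2 to replace $\Theta^l\Pi\Omega$ by $\Theta_+^j\Theta^{l-j}\pi_\ell\Omega$, or use the time-reversed statement. For $l/2<j\le2l$, use monotonicity in $j$. For $j>2l$, use localization.

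*Step 2: the first two operators.* By Lemma 4.1(b), up to $C(4^{-j}+\rho)$ we have
$$\Theta^{\pm1}\Theta_+^j=\Theta_+^{j\pm1},\qquad \Theta_-^j\Theta^{\pm1}=\Theta_-^{j\pm1}.$$
Also $\|\Theta_-L_{z'}\Theta_+^j\|\le\|z'\|\|\Theta_-\Theta_+^j\|$ for invariant $z'$, because $L_{z'}$ commutes with $\mathsf P$. This bounds the first operator and the adjoint of the second.

*Step 3: a recursion.* For $w\in\{v,v^*\}$ put
$$\mathbf w_m=w_{[m]}\cdots w_{[1]},\qquad X=\mathbf w_m^*z_{[m]}\mathbf w_m,\qquad \sigma^w_m(z)=V_m^*XV_m.$$
We claim that, for $m\ge2$,
$$\sigma^w_m(z)=\sigma_{m-1}^w\big(Nq\operatorname{tr}(w^*zw)-q^2(w^*z)^tw^*\big)+O(2^{-m}+m\rho).\tag{4.3}$$

In degree $n$ we have $\sigma^w_m(z)=\frac{d_n}{d_{n+m}}\varpi_m^*(X\otimes p_{n+m})\varpi_m$, and $\frac{d_n}{d_{n+m}}\|\varpi_m\|^2\le2^m$. Let $p_m'$ be $p_m$ acting on the last $m$ row letters. By (3.1),
$$\|p_{n+m}-p_{n+m-1}p_m'\|\le(2/N)^{m-1}.$$
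Move $p'_m$ through $\varpi_m$ onto the created legs and sum over the last row letter. Up to $O(2^{-m})$, this gives
$$\sigma_m^w(z)=q\,V_{m-1}^*\operatorname{Tr}_{[m]}(Xp_m)V_{m-1},$$
where $\operatorname{Tr}_{[m]}$ is the unnormalized partial trace.

Insert Wenzl's recursion for $p_m$. The projection $p_{m-1}$ fixes the range of $V_{m-1}$ and commutes with $X$ up to $Cm\rho$. So, up to the allowed error, $\sigma_m^w(z)$ is the compression by $V_{m-1}$ of
$$q\operatorname{Tr}_{[m]}X-q^2\operatorname{Tr}_{[m]}(X\,Ne_{m-1}).$$
By (4.1),
$$Xe_{m-1}=\mathbf w_{m-1}^*(w^*z)_{[m]}e_{m-1}\mathbf w_{m-2}+O(\rho).$$
Finally, $\operatorname{Tr}_{[m]}(y_{[m]}Ne_{m-1})=(y^t)_{[m-1]}$ for any matrix $y$, and $q^2N^2\le4$. This proves (4.3).

*Step 4: the last two operators.* Let $\psi=\Theta_+^i\xi$ with $\|\xi\|\le1$. By Lemma 4.1(b),
$$\|\psi\|^2-\|\Theta_+^m\psi\|^2\le Cm(4^{-i}+\rho)^2.$$
So for $m=i,i+1$ we may drop $p^{\rm col}$ from (3.3) on such vectors. Between two such vectors, $\Theta_+^{*m}L_z\Theta_+^m$ then becomes $\sigma_m^{v^*}(z)$, since the $B$'s cancel. For $w=v^*$ the argument on the right of (4.3) is $\Lambda_+z$. This bounds the third operator for $j=2i$, and hence for $j=2i+1$.

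For the fourth operator we may take $B=1$, by Lemma 4.3, since $U$ commutes with every $L_{z'}$. The time-reversed system then has $(A,B)=(1,v)$, and $z$ acts on its leg 2. The same argument turns $\Theta_-^{m+1}L_z\Theta_-^{*(m+1)}$ into $g^*\sigma_m^v(vzv^*)g$, where $g=v_{[0]}v_{[-1]}$. By (4.3), this is $g^*\sigma_{m-1}^v(v(\Lambda_-z)v^*)g$ up to the allowed error. This gives the fourth bound. ∎

## 5. Noise with prescribed covariance

We first average a kernel over about $1/\rho$ steps of $\Theta$. Averaging along $\Theta_+$ keeps the terms exactly orthogonal, so the loss of squared norm is only $O(\rho^2)$ per step.

**Lemma 5.1.** There is a linear map $\mathcal F_\ell$ from admissible kernels of degree at most $4\ell$ to admissible kernels with the following properties. For admissible contractions $Y,Y'$ of degree less than $4\ell$:

1. $\mathcal F_\ell(\Theta Y)\Omega\approx\mathcal F_\ell(Y)\Omega$.
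2. $\mathbb E\big(\mathcal F_\ell(Y)^*\mathcal F_\ell(Y')\big)\approx\sum_{|k|\le30\ell}\Omega^*Y^*\Theta^k\Pi Y'\Omega$.
3. $\mathcal F_\ell(Y)\Theta\Omega\approx\mathcal F_\ell(Y\Theta)\Omega$.
4. $\mathcal F_{\ell_0}(1)\Omega\approx\mathcal F_\ell(1)\Omega$, where $\ell_0=\lceil\log^2(1/\rho)\rceil$.

*Proof.* Let $\nu=\lceil1/\rho\rceil$. Put $c_k=\sqrt{2/\nu}\sin(\pi(k-\nu)/\nu)$ for $\nu\le k\le2\nu$, and $c_k=0$ otherwise. Then $\sum c_k^2=1$ and $\sum(c_{k+1}-c_k)^2\le C\rho^2$. In degrees at most $30\ell$ define
$$\mathcal G=\sum_kc_k\sum_n\Theta_+^{k-n}E_n .$$
Then $\|\mathcal G\|\le\ell^C$ and $\mathcal G\Theta_+=\mathcal G$. By (A3), we can define an admissible kernel by
$$\mathcal F_\ell(Y)\Omega=\mathcal G\psi,\qquad \psi=\Theta^{20\ell}\pi_\ell Y\Omega .$$

Since $\Theta_-^jY\Omega=0$ for $j>4\ell$, Lemma 4.2 applies with $c=\log 2$ and $M=2^{4\ell}$. It gives
$$\psi\approx\Theta_+^{10\ell}\Theta^{10\ell}\pi_\ell Y\Omega,\qquad\Theta^k\psi\approx\Theta_+^k\psi\quad(0\le k\le30\ell).\tag{5.1}$$
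Together with Lemma 4.1(c), this proves (1). Lemma 4.2 applied to $\Omega$ proves (4).

For (2), take $\xi,\xi'$ of norm at most $1$ in the range of $\Theta_+^{10\ell}$, and $m\le2\nu$. Then
$$(\Theta_+^m\xi)^*\Theta_+^m\xi'=\xi^*\xi'-\sum_{i<m}(\Theta_-\Theta_+^i\xi)^*\Theta_-\Theta_+^i\xi'=\xi^*\xi'+O(\nu\rho^2).$$
Different values of $k$ in $\mathcal G$ give different degrees. Hence
$$(\mathcal G\psi)^*\mathcal G\psi'\approx\sum_{k\ge0}\psi^*\Theta_+^k\psi'+\sum_{k>0}(\Theta_+^k\psi)^*\psi'.$$
Terms with $k>30\ell$ vanish, and (5.1) gives (2).

For (3), define right multiplication on operators $\xi:\mathcal H_0\to\mathcal H$ by
$$\mathsf R\xi=-\sum_{ij}u_{ij}^{\rm right}\,\xi\,A_1(f_{ij})_1B_1\Sigma .$$
Then $\mathsf R(K\Omega)=K\Theta\Omega$, and $\mathsf R$ commutes with $\Theta$. Split $\mathsf R=\mathsf R_++\mathsf R_-$ by degree. In each degree, $\|\mathsf R_+\|\le\sqrt{Nq}\le\sqrt2$. Comparing degrees gives $[\mathsf R,\Theta_+]=-[\mathsf R_+,\Theta_-]$, which therefore has norm at most $3$ in each degree.

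In degree $n$, (3.1) gives $\|s_i^*t_j-t_js_i^*\|\le(2/N)^{n-1}$. This is the asymptotic commutation behind the Akemann–Ostrand property in [V1]. So the commutator is also bounded by $CN^4(2/N)^{n-1}$. The two bounds together give $C2^{-n}$, uniformly in $N$.

Write $\psi_n=E_n\psi$. It follows that
$$\mathsf R\mathcal G\psi=\sum_kc_k\sum_n\Theta_+^{k-n}(\mathsf R_++\mathsf R_-)\psi_n+O\Big(\sum_n2^{-n}\|\psi_n\|\Big),$$
and the error is $\approx0$ by (5.1). The expression for $\mathcal G\mathsf R\psi$ is the same sum with $c_{k\pm1}$ in front of $\mathsf R_\pm$. The difference between the sums is at most $C\rho\sum_{n,\pm}\|\mathsf R_\pm\psi_n\|$. This is $\approx0$, because $\|\mathsf R\psi\|\le1$ and $\mathsf R_-\psi_n=E_{n-1}\mathsf R\psi-\mathsf R_+\psi_{n-2}$. ∎

**Proposition 5.2.** There is an absolute $a>0$ such that the following holds for all sufficiently large $N$ and sufficiently small $\rho$, both thresholds being absolute. Put $\lambda=\rho^{-a}$, and suppose $({\rm id}\otimes\tau)\Delta=0$. Then there is an admissible kernel $K$ for which
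$$J=L_{|x|}K-R_{|x|}\Theta^*K,\qquad b=\beta_R(KK^*)+\beta_L(\Theta^*KK^*\Theta)$$
satisfy
$$\|\mathbb E(JJ^*)\|^{1/2}\le\rho\log^C(1/\rho),\qquad\|b\|\le C,\qquad\operatorname{dist}(b+2\lambda\Delta,\mathbb C1)\le\lambda\rho/100 .$$

*Proof.* Take $\ell=\lceil\lambda^2\rceil$, with $a$ so small that every error $\ell^C\rho$ below is at most $\rho^{1/2}$. The notation $o(1)$ refers to $N\to\infty$ and $\rho\to0$, uniformly in $x$.

*Step 1: construction.* Since $x$ is real, $\operatorname{tr}(x^*x)=\operatorname{tr}(xx^*)$. Therefore
$$y:=\operatorname{tr}\Delta=\operatorname{tr}(v\Delta v^*).$$
The maps $z\mapsto\Theta^{\pm1}\#z$ have norm at most $N$. So the equations
$$z_\pm=\Delta+q^2\,\Theta^{\mp1}\#z_\pm$$
have unique solutions. They are invariant, and $z_\pm=\Delta+O(\rho/N)$.

Cauchy–Schwarz and the estimate preceding (4.1) give, for $z'=\Theta^{\pm1}\#z$,
$$\operatorname{tr}z'=-\operatorname{tr}(vzv^*)+O(\rho\|z\|),\qquad\operatorname{tr}(vz'v^*)=-\operatorname{tr}z+O(\rho\|z\|).$$
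Hence both $\operatorname{tr}z_\pm$ and $\operatorname{tr}(vz_\pm v^*)$ equal $y/(1+q^2)+O(\rho^2)$. Consequently the kernels
$$Z_+=\Theta^*L_{z_+}\Theta-L_{z_+-\Delta+y},\qquad Z_-=\Theta L_{z_-}\Theta^*-L_{z_--\Delta+v^*yv}$$
are within $O(\rho^2)$ of $Z_\pm(z_\pm)$. By Lemma 4.5, $\rho^{-1}Z_\pm\Theta^{\pm l}\Pi\Omega$ is a turn at $l$. Define
$$Y=L_{z_++z_--\Delta}+\sum_{l=0}^{\ell}\Big(1-\frac l\ell\Big)\big(Z_+\Theta^l+Z_-\Theta^{-l}\big),$$
$$S_0=\mathcal F_{\ell_0}(1),\qquad S_1=\mathcal F_\ell(Y\pi_\ell),\qquad K=(S_0-\lambda S_1)^*.$$
Lemmas 5.1(2) and 4.4 give $\|S_0\Omega\|\le C$. Also $\|S_1\Omega\|\le\ell^C\rho$. Thus $\|K^*\Omega\|\le C$.

*Step 2: the bound on $J$.* Telescoping, and using $\Theta L_y=L_{v^*yv}\Theta$, gives the exact identity
$$Y(1-\Theta)=(1-\Theta)\big(L_{z_--y}+\Theta^*L_{z_+}\Theta\big)-\frac1\ell\sum_{l=1}^{\ell}Z_+\Theta^l+\frac1\ell\sum_{l=0}^{\ell-1}Z_-\Theta^{-l}.$$
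Multiply on the right by $\pi_\ell$ and apply $\mathcal F_\ell(\cdot)\Omega$. Up to $\ell^C\rho^2$, the left side becomes $S_1(1-\Theta)\Omega$ by Lemma 5.1(3), and the first term on the right vanishes by Lemma 5.1(1).

The summands in each remaining sum are almost orthogonal, by Lemmas 5.1(2) and 4.4. Hence
$$\|S_1(1-\Theta)\Omega\|\le C\rho\,\ell^{-1/2}.$$
Lemma 5.1 at scale $\ell_0$ gives $\|S_0(1-\Theta)\Omega\|\le\ell_0^C\rho$. Therefore
$$\|K^*(1-\Theta)\Omega\|\le\rho\log^C(1/\rho).\tag{5.2}$$
Since $J^*\Omega=K^*\Omega L_{|x|}-K^*\Theta\Omega R_{|x|}$, the bound on $J$ follows.

By (A2) and (5.2), $\|b\|\le C$ and
$$b=\beta\mathbb E(S_0^*S_0)-2\lambda\operatorname{Re}\beta\mathbb E(S_0^*S_1)+o(\lambda\rho).\tag{5.3}$$

*Step 3: the first term of (5.3) is almost scalar.* Up to $\ell_0^C\rho$, the operator $\mathbb E(S_0^*S_0)$ equals $\sum_{|k|\le30\ell_0}\Omega^*\Theta^k\pi_{\ell_0}\Omega$. By Lemma 4.3 and its time reversal, we may set $A=B=1$ in this sum, with the same kind of error.

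The result lies in $M_N\otimes M_N$. It commutes with $o\otimes o$ for every $o\in O(N)$, because $u\mapsto ouo^t$ preserves $\varphi$. Its partial traces are therefore scalar.

*Step 4: $\beta\mathbb E(S_0^*S_1)=\Delta+o(\rho)$.* By Lemma 5.1(2) and (4),
$$\mathbb E(S_0^*S_1)=\sum_{|k|\le30\ell}\Omega^*\Theta^k\Pi Y\Pi\Omega+O(\ell^C\rho^2).$$
Expand $Y$. By Lemma 4.4, the term indexed by $(k,l)$ has norm at most $C\rho e^{-c(|k|+l)}+\ell^C\rho^2$. So it suffices to evaluate each fixed term up to $o(\rho)$.

Cauchy–Schwarz gives $\|\beta(Xe)\|\le2\|X\|/N$ for $X\in\mathcal N$. We may therefore replace $\Omega$ on both sides by $\Omega'=\Omega(1-e)$.

By (4.1), $eA_1=eA_2^*+O(\rho)$. In $\Theta\Omega$ the new leg is paired with the row letter, so $\|e\Theta\Omega\|\le1/N+C\rho$. The same holds for $\Theta^*$. Lemma 4.1 now gives, for fixed $j\geq0$,
$$\Pi\Omega'=\Omega'+o(1),\qquad\Theta^j\Omega'=\Theta_+^j\Omega'+o(1),\qquad\Theta^{-j}\Omega'=\Theta_-^{*j}\Omega'+o(1).$$
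Thus, when (3.3) is applied to $\Omega'$, we may drop $p^{\rm col}$. Since $d_j/N^j\to1$, we may also replace $V_j$ by $N^{-j/2}\varpi_j$.

Put $\mu(i,j;z)=(\Theta^i\Omega')^*L_z\Theta^j\Omega'$. Since $z_\pm=\Delta+O(\rho/N)$, the terms to be evaluated are the $\mu(i,j;z)$ with
$$z=\Delta\ \ (j=0),\qquad z=\Delta-v^*yv\ \ (j\ge1),\qquad z=\Delta-y\ \ (j\le-1).$$
The cases are as follows.

- If $|i|\ne|j|$, the term is $o(\rho)$ by comparing degrees.
- If $i=-j\ne0$, one vector is almost in the range of $\mathsf P$ and the other almost in its kernel. Since $L_z$ commutes with $\mathsf P$, the term is $o(\rho)$.
- If $i=j\ge1$, summing over the last created leg in (3.3) produces the factor $\operatorname{tr}(vzv^*)=0$. So the term is $o(\rho)$.
- If $i=j\le-2$, take $B=1$ by Lemma 4.3. Then $z$ acts on a created leg of the reversed system, which produces the factor $\operatorname{tr}z=0$. So the term is $o(\rho)$.
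- If $i=j=-1$, use $\Theta L_z\Theta^*=A_1z_2A_1^*$, where $z_2$ is $z$ acting on leg 2. The map $\beta_L$ kills this because $\operatorname{tr}z=0$. The map $\beta_R$ kills it because $({\rm id}\otimes\tau)z=0$.
- If $i=j=0$, the contribution is $\beta(L_\Delta)=\Delta+\tau(\Delta)=\Delta$, up to $o(\rho)$.

This proves Step 4. Inserting Steps 3 and 4 in (5.3) completes the proof. ∎

## 6. Correcting an approximate solution

The matrix $W_t$ is a circular Brownian motion for the filtration $M_N(\mathcal P_t)$. We use the free Itô calculus of [BS]. For adapted kernels it provides the bound
$$\Big\|\int K_t\#dW_t\Big\|\le4\Big(\int\|K_t\|^2dt\Big)^{1/2}\tag{6.1}$$
and the product rules
$$(K\#dW)\,y\,(K'\#dW)^*=\beta_L(R_yKK'^*)\,dt,\qquad(K'\#dW)^*\,y\,(K\#dW)=\beta_R(L_yKK'^*)\,dt.$$
Products with two factors $dW$, or two factors $dW^*$, vanish.

Admissibility allows a much better bound than (6.1). The proof adapts the moment argument of [BS].

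**Lemma 6.1.** Let $J_t$ be a finite sum of tensors of norm-continuous adapted processes. Suppose each $J_t$ is admissible and $\|\mathbb E(J_tJ_t^*)\|\le\kappa^2$. Then $X_t=\int_0^t\big(J\#dW+(J\#dW)^*\big)$ satisfies $\|X_t\|\le4\kappa\sqrt t$.

*Proof.* By (A1), $X_t$ is invariant. Itô's formula and (A2) give
$$\frac d{dt}\tau(X^{2m})=2m\sum_{i+j=2m-2}\tau\big(L_{X^i}R_{X^j}\mathbb E(JJ^*)\big)\le2m\kappa^2\sum_{i+j=2m-2}\tau(|X|^i)\tau(|X|^j).$$
By Cauchy–Schwarz, the terms with odd $i,j$ sum to at most those with even $i,j$. So the right side is at most $4\kappa^2m\sum_{i+j=m-1}\tau(X^{2i})\tau(X^{2j})$.

The moments of a semicircular variable of variance $4\kappa^2t$ satisfy this recursion with equality. By induction they dominate the even moments of $X_t$. ∎

**Proposition 6.2.** Let $N$ be large and $\rho$ small, with absolute thresholds. Let $x_0\in M_N(\mathcal P_T)$ be real and equivariant, with
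$$\|x_0^*x_0-1\|\le\rho/2,\qquad({\rm id}\otimes\tau)(x_0^*x_0)=1.$$
Then there is a real equivariant unitary $x_\infty\in M_N(\mathcal P)$ whose conditional expectation onto $M_N(\mathcal P_T)$ is $x_0g$, where $g\in M_N(\mathbb R)$ and $\|g-1\|\le C\rho^a$.

*Proof.* Count time from $T$. With $v,K,b$ the functions of $x$ constructed above, and $s=({\rm id}\otimes\tau)b$, consider
$$dx=v(K\#dW)+\overline{v(K\#dW)}-\tfrac12xs\,dt .$$
The noise term equals $v\big(K\#dW-(\Theta^*K\#dW)^*\big)$, so $dx^*dx=b\,dt$. Since the noise is real, $s$ is a real symmetric matrix.

For fixed $N$ and $\rho$, the formula for $K$ makes sense for every real equivariant $x$ with $\|x^*x-1\|\le\frac12$. It is a finite sum of tensors whose factors are Lipschitz functions of $x$ and respect the filtration. By (6.1), Picard iteration gives a norm-continuous solution, which extends as long as $\|x^*x-1\|\le\rho$. By (A1), the iterates and the solution are real and equivariant.

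Itô's formula for $\Delta=x^*x-1$ reads
$$d\Delta=J\#dW+(J\#dW)^*+\big(b-s-\tfrac12(\Delta s+s\Delta)\big)dt .$$
Thus $({\rm id}\otimes\tau)\Delta$ solves a homogeneous linear equation and stays zero. While $\|\Delta\|\le\rho$, Proposition 5.2 shows that the drift is within $\lambda\rho/25$ of $-2\lambda\Delta$. Variation of constants and Lemma 6.1 give, for $t\le1/\lambda$,
$$\|\Delta_t\|\le e^{-2\lambda t}\frac\rho2+\frac\rho{50}+C\lambda^{-1/2}\rho\log^C(1/\rho)\le e^{-2\lambda t}\frac\rho2+\frac\rho{25}.$$
So the solution exists up to time $1/\lambda=\rho^a$, at which point $\|\Delta\|\le\rho/4$.

Repeat with $\rho/2,\rho/4,\dots$. The total time is at most $C\rho^a$. Since $\|b\|\le C$, the process converges in $L^2$, and it is bounded in norm. Its limit $x_\infty$ is real and equivariant and satisfies $x_\infty^*x_\infty=1$. It is unitary because $M_N(\mathcal P)$ is finite.

Finally, the conditional expectation of $x_t$ is $x_0g_t$, where $g_0=1$ and $\dot g=-\frac12gs$. This gives the bound on $g$. ∎

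## 7. An initial approximate solution

**Lemma 7.1.** Let $v$ be equivariant, not necessarily unitary, with $\|v\|,\|\bar v\|\le10$. Then $\|\beta(\Theta_v^k)\|\le C_k/N$ for every $k\ge1$.

*Proof.* Put
$$X=\Omega^*\Theta^k\Omega=\sum_{j=1}^{k-1}\Omega^*\Theta^{k-1-j}\Theta_-\Theta_+^j\Omega.$$
By (3.1) and (3.3), for $\xi\in\mathcal H_0$,
$$\|\Theta_-\Theta_+^j\Omega\xi\|\le C\sum_{i=0}^{j-1}\big\|e_{[i-1],[i]}\,B_{[j-1]}\cdots B_{[-1]}A_{[j]}\cdots A_{[1]}V_j\Omega\xi\big\|.$$
Replacing $V_j$ by $N^{-j/2}\varpi_j$ costs $C_k\|\xi\|/N$.

For $i\ge1$, leg $[i]$ is paired with a row letter, acted on by $BA$, and contracted with leg $[i-1]$. This produces the factor $N^{-1}(BA)^t=N^{-1}A^tB^t$, of norm at most $100/N$. For $i=0$ we have $eB_1B_2=e(B^tB)_2=eR_y$ for some $y$ with $\|y\|\le100$. Hence
$$X^*X\le C_k(R_y^*eR_y+N^{-2}).$$
Both $\beta_L$ and $\beta_R$ of the right side are at most $C_k/N^2$. Conclude by the Schwarz inequality and (A2). ∎

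**Proposition 7.2.** For every $\epsilon>0$ there is $T$ with the following property. For all sufficiently large $N$, there is a real equivariant $x\in M_N(\mathcal P_T)$, with entries free from those of $G$, such that $\|x^*x-1\|\le\epsilon$.

*Proof.* Let $v_0$ be the polar part of the circular matrix $G'+iG''$. It is equivariant, and it is a Haar unitary free from $M_N(\mathbb C)$ [VDN].

We first check that $\|\bar v_0\|=\|v_0^t\|\le2$. In $L^2(M_N*W^*(v_0))$, let $p$ project onto the reduced words that begin in $W^*(v_0)$. Then $v_0=pv_0+(1-p)v_0p$, and $pzp=\operatorname{tr}(z)p$ for $z\in M_N$. So each of the two summands contributes a contraction to $v_0^t=\sum f_{ij}v_0f_{ij}$.

Fix an integer $m$, put $K=m^{-1/2}\sum_{k=0}^{m-1}\Theta_v^k$, and solve
$$dv=v\big(K\#dW-(K\#dW)^*\big)-v\,dt$$
starting from $v_0$. The solution is equivariant. Put $\delta(t)=\|vv^*-1\|$, and work on an interval within $[0,T]$ on which $\delta\le\frac12$ and $\|\bar v\|\le10$.

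There $\Theta_v$ is within $C\delta$ of a unitary, so Lemma 7.1 gives $\|\beta(KK^*)-2\|\le C_m(\delta+1/N)$. Itô's formula gives
$$d(vv^*)=v\big(\beta(KK^*)-2\big)v^*\,dt.$$
By Gronwall's inequality, $\delta\le C_{m,T}/N$.

Next put $J'=(L_v+\Sigma R_{v^*})K$. Then
$$d(v-\bar v)=J'\#dW-(\Sigma J'\#dW)^*-(v-\bar v)\,dt .$$
The kernel $J'$ is within $C_m\delta$ of $L_v(1-\Theta_v)K$, so $\|J'\|\le2m^{-1/2}+C_m\delta$. By (6.1),
$$\|v_t-\bar v_t\|\le3e^{-t}+Cm^{-1/2}+C_{m,T}/N .$$
Choose $m$ and $T$ large, and then $N$ large. The two assumed bounds then hold strictly, so the solution exists on $[0,T]$. Take $x=(v_T+\bar v_T)/2$. ∎

## 8. Proof of Theorem (2) and (3)

Fix an absolute $\rho$ so small that Proposition 6.2 applies and gives $\|g-1\|\le1/4$. Put $\epsilon=\rho/100$, and for large $N$ take $x$ from Proposition 7.2.

The Fock representation gives $\|G\|\le2$. So $x'=x+\epsilon G$ satisfies $\|x'^*x'-1\|\le6\epsilon$. The matrix $s_0=({\rm id}\otimes\tau)(x'^*x')$ is real symmetric, and $x_0=x's_0^{-1/2}$ satisfies the hypotheses of Proposition 6.2. We obtain a real equivariant unitary $x_\infty$ with
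$$\tau(G^*x_\infty)=\epsilon\operatorname{tr}(s_0^{-1/2}g)\ge\gamma:=\epsilon/2.\tag{8.1}$$
The constant $\gamma$ is absolute.

**The embedding.** The assignment $u\mapsto x_\infty$ defines a $*$-homomorphism $\Phi:\mathcal A\to\mathcal P$, which intertwines the coproduct with $\alpha$. Since $\alpha$ preserves the trace, $\tau\circ\Phi$ equals the convolution $\varphi*(\tau\circ\Phi)$, which is $\varphi$. So $\Phi$ extends to an embedding $\mathcal M_N\subset\mathcal P\subset L(\mathbb F_2)$. This proves (3).

**The lower bound.** Fix a neighbourhood $\mathcal O$ of the law of $u$. By Kaplansky's theorem, approximate the entries of $x_\infty$ in $L^2$ by self-adjoint contractions that are polynomials in finitely many free semicircular generators, including the entries of $G$. Evaluate these polynomials on independent $n\times n$ GUE matrices, and truncate their spectra to $[-2,2]$.

By asymptotic freeness [VDN] and (8.1), the resulting random matrix $X$ satisfies, with probability tending to one,
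$$X\in\Gamma^{(n)}(\mathcal O),\qquad\|X\|_2\le2,\qquad\|G^{(n)}\|_2\le2,\qquad\tau(G^{(n)*}X)\ge3\gamma/4 .$$
Here $G^{(n)}$ is the GUE model of $G$.

Put $\delta=\gamma/56$ and $k_n=K^{\rm orb}_\delta(\Gamma^{(n)}(\mathcal O))$, using the normalized $L^2$ norm of $M_N(M_n)$. This normalization does not affect $h$. Combine an optimal orbital cover with an operator-norm $\delta$-net of $U(n)$. This gives a deterministic set of at most $k_n(C/\delta)^{n^2}$ real matrices $Y$ with $\|Y\|_2\le3$, such that every $X$ as above is within $7\delta$ of one of them. That $Y$ satisfies $\tau(G^{(n)*}Y)\ge\gamma/2$.

For fixed $Y$, the variable $\tau(G^{(n)*}Y)$ is a centred real Gaussian of variance $\|Y\|_2^2/(N^2n^2)$. The union bound gives
$$1-o(1)\le k_n\,(C/\delta)^{n^2}\exp(-\gamma^2N^2n^2/72)\qquad(n\to\infty).$$
Since $\delta$ does not depend on $\mathcal O$,
$$h(\mathcal M_N)\ge\frac{\gamma^2N^2}{72}-\log\frac C\gamma .$$
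For large $N$ this is at least $cN^2$, which proves (2). ∎
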